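# Exact Typical Performance Threshold for Maximum Coverage on Biregular Random Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For maximum coverage on $(L,R)$-biregular random graphs, linear-programming relaxation and the replica-symmetric cavity method give the same cover ratio. In the low-density region, this value was predicted to be correct until the replica-symmetric solution becomes unstable. We determine the true threshold rigorously for all but finitely many pairs $(L,R)$. It is given by an explicit formula with one step of replica symmetry breaking. Unless the instance has an exact cover, the threshold lies far below the predicted one, and the optimal cover ratio has a kink there. Equivalently, we find the limiting matching ratio of random regular uniform hypergraphs. The formula is an upper bound for all $L,R\ge2$.

## I. Introduction

An approximation method may be poor in the worst case and yet asymptotically exact on random instances. Such exactness usually ends at a threshold of a control parameter. Spin-glass theory predicts these thresholds through replica symmetry (RS) and its breaking (RSB).

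Takabe, Maehara, and Hukushima [1] studied maximum coverage (max-COV) with sets of size $L$, each element lying in $R$ sets. When a fraction $\rho_x\le1/R$ of the sets is chosen, the RS solution and linear-programming (LP) relaxation both give the cover ratio $R\rho_x$. From the divergence of the spin-glass susceptibility, they located the common threshold of belief propagation and LP relaxation at
$$\rho_x^{\rm RS}=\frac1{1+\sqrt{(L-1)(R-1)}}.$$

The true threshold is the density of a largest family of disjoint sets, that is, the matching ratio of a random regular hypergraph. Cooper, Frieze, Molloy, and Reed [2] decided when a perfect matching exists. Li [3] proved RS formulas in restricted ranges and a first-moment upper bound on the matching number. For $R=2$, the problem is that of independent sets in regular graphs. There the one-step RSB (1RSB) prediction was proved for large $L$ by Ding, Sly, and Sun [4], and for $L\ge20$ by Csóka and Harangi [5].

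For $R\ge3$, nonrigorous 1RSB calculations are available [6,7]. To our knowledge, no exact value has been proved for any $R\ge3$ in the absence of a perfect matching. The recent proofs of the Mézard–Parisi formula for Poisson-diluted models [8] optimize over all RSB levels and do not show that one level suffices.

In this paper we prove the 1RSB formula for all but finitely many $(L,R)$. The estimates are uniform in $R$ and hold all the way to the perfect-matching boundary.

Several tools are taken from earlier work. The upper bound uses the interpolation method [9]. The lower bound follows the strategy of [4], a second-moment calculation on frozen configurations, whose hypergraph equations appear in [7]. We also restrict the count to well-separated configurations as in [10], and finish by concentration as in [11]. The new work lies in the three pair estimates of Secs. V and VI A.

The paper is arranged as follows. Section II states the result, and Sec. III proves the upper bound. Section IV constructs the 1RSB solution. Sections V and VI treat distant and nearby pairs of frozen configurations. Section VII completes the proof and compares thresholds. Section VIII gives a summary.

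## II. Max-cover problem and its threshold

### A. Maximum coverage problem

Fix $L,R\ge2$, and let $N\to\infty$ through multiples of $R$. There are $N$ sets with $L$ half-edges each and $M=LN/R$ elements with $R$ half-edges each. A uniformly random bijection joins the two kinds of half-edges. The graph is simple with probability bounded away from zero, so high-probability statements also hold for simple graphs.

Let $\Gamma(S)$ be the elements covered by a family $S$ of sets, and put
$$C(K)=\max_{|S|\le K}|\Gamma(S)|,\qquad \rho_y(\rho_x;N)=\mathbb E\,C(\lfloor\rho_xN\rfloor)/M .$$
Call $S$ a *packing* if $|\Gamma(S)|=L|S|$, and let $\nu$ be the largest size of a packing. Then
$$\nu=\max_S\{|\Gamma(S)|-(L-1)|S|\}.\tag{1}$$
Indeed, a packing has value $|S|$. In a smallest maximizer, each member covers $L$ elements that no other member covers, so that maximizer is a packing. Consequently,
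$$C(K)=LK\ \text{ for }K\le\nu,\qquad C(K)\le\min\{LK,(L-1)K+\nu\}.\tag{2}$$

Switching two edges changes $f=\nu$ or $f=C(K)$ by at most two. Azuma's inequality therefore gives a constant $a=a(L,R)>0$ such that
$$\mathbb P(|f-\mathbb Ef|\ge\epsilon N)\le2e^{-a\epsilon^2N}.\tag{3}$$

### B. Typical performance threshold

By Eq. (2), the LP and RS value $R\rho_x$ is asymptotically optimal precisely up to $\rho_x=\lim\nu/N$, when this limit exists. For $0<w<1$, define
$$\bar w=1-w,\qquad p=w^{L-1},\qquad q=1-p,\qquad\theta=q^{R-1},\qquad\lambda=\frac{\theta\bar w}{w(1-\theta)},$$
$$Z=1+(\lambda-1)pw,\qquad Z'=\lambda-(\lambda-1)q^R=\frac{Z\theta}{w},\qquad\Psi=\frac LR\ln Z'-(L-1)\ln Z .$$
Set
$$\rho^*=\inf_{w:\ \lambda>1}\frac{\Psi}{\ln\lambda},\qquad\sigma_R=1+\frac{\ln R}{(R-1)\ln\frac R{R-1}}.\tag{4}$$

**Theorem 1.**

(a) For all $L,R\ge2$, we have $\limsup\mathbb E\nu/N\le\rho^*$ and
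$$\limsup_{N\to\infty}\rho_y(\rho_x;N)\le R\rho_x-\frac RL\max\{\rho_x-\rho^*,0\}.\tag{5}$$

(b) There is an absolute constant $L_0$ with the following property. If $L\ge L_0$ and $L>\sigma_R$, then $\nu/N\to\rho^*$ in probability, and
$$\rho^*<\frac1R,\qquad\rho^*\le\frac{6\ln(LR)}{LR}.$$
Moreover, for some $\delta=\delta(L,R)>0$, the ratio $\rho_y(\rho_x;N)$ converges to the right-hand side of Eq. (5) for all $0\le\rho_x\le\rho^*+\delta$.

(c) If $L<\sigma_R$, then $\nu/N\to\rho^*=1/R$ in probability.

The equality $L=\sigma_R$ reads $R(R-1)^k=R^k$ with $k=(L-1)(R-1)$, which forces $L=R=2$. Since $\sigma_R\to\infty$, parts (b) and (c) cover all but finitely many pairs. Part (c) is a consequence of [2].

## III. Upper bound by interpolation

We prove Theorem 1(a). Fix $w$ with $\lambda>1$, and put $c=1-1/\lambda$. Replace the elements by *clauses*, which are disjoint groups of half-edges of the sets. A clause of size $R$ is always active. Each clause of size one is active independently with probability $\theta$. Define the integer energy
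$$\mathcal U=\min_S\big\{(L-1)|S|+\#\{\text{active clauses with no half-edge in }S\}\big\}.$$
For the original graph, Eq. (1) gives $\mathcal U=M-\nu$.

Fix $\epsilon>0$. At time $t\in[0,1]$, take independent Poisson numbers of clauses of sizes $R$ and one, with means $t(1-\epsilon)M$ and $(1-t)(1-\epsilon)RM$. Place them on uniformly random distinct half-edges. Let
$$\varphi(t)=\mathbb E\ln\mathbb E_{\rm act}\lambda^{-\mathcal U},$$
where the inner average is over activities only. At least $\epsilon LN/2$ half-edges remain unused, except with exponentially small probability. The logarithm is set to zero if the clauses do not fit.

Differentiating the Poisson weights gives $\varphi'=(1-\epsilon)M\,\mathbb E(\Delta_R-R\Delta_1)+o(N)$. Here $\Delta_j$ is the mean change of the logarithm when a clause of size $j$ is added.

For given activities, let $\mathcal F$ consist of the unused half-edges whose set belongs to no minimizer. A new active clause raises $\mathcal U$ by one if it lies in $\mathcal F$, and otherwise leaves $\mathcal U$ unchanged. Let $\langle\cdot\rangle$ average over independent replicas of the activities, each tilted by $\lambda^{-\mathcal U}$. Let $f_k$ be the fraction of unused half-edges lying in $\mathcal F$ in each of $k$ replicas. Expanding the logarithm gives
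$$\Delta_R-R\Delta_1=-\sum_{k\ge1}\frac{c^k}k\big\langle f_k^R-Rq^{k(R-1)}f_k\big\rangle+o(1)\le-(R-1)\ln(1-cq^R)+o(1),$$
because $x^R-Ry^{R-1}x\ge-(R-1)y^R$ for $x,y\ge0$.

Each clause changes the energy by at most one. Hence, up to errors $O(\epsilon N)+o(N)$,
$$\varphi(1)=-(M-\mathbb E\nu)\ln\lambda,\qquad\varphi(0)=N\ln\mathbb E\lambda^{-\min\{L-1,\,{\rm Bin}(L,\theta)\}}.$$
Since $1-c\theta=\theta/(\lambda w)$, the last expectation equals
$$(1-c\theta)^L+(\lambda-1)(\theta/\lambda)^L=Z\Big(\frac{Z'}{\lambda Z}\Big)^L .$$
Also $1-cq^R=Z'/\lambda$. Integrating over $t$ and letting $\epsilon\to0$ yields $\limsup\mathbb E\nu/N\le\Psi/\ln\lambda$. Equation (5) follows from Eq. (2). ∎

## IV. One-step RSB solution

### A. Frozen configurations

A *frozen configuration* gives each edge $e$ two bits obeying these rules:

- $h_e=1$ exactly when $u=0$ on all other edges at its set.
- $u_e=1$ exactly when $h=1$ on some other edge at its element.

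We write the pair $(h,u)$ as a letter: $\mathsf A=(1,0)$, $\mathsf F=(1,1)$, $\mathsf B=(0,1)$, $\mathsf V=(0,0)$. The letters at a vertex form one of the following words.

| Vertex | Name | Word |
|---|---|---|
| set | frozen | all $\mathsf A$ |
| set | free | one $\mathsf F$, the rest $\mathsf V$ |
| set | blocked | at least two $\mathsf B$, the rest $\mathsf V$ |
| element | vacant | all $\mathsf V$ |
| element | owned | one $\mathsf A$, the rest $\mathsf B$ |
| element | shared | at least two $\mathsf F$, the rest $\mathsf B$ |

Define a law $\mu_0$ of set words $X$ by taking independent bits $u$ with $\mathbb P(u=0)=w$, and multiplying the weight of the all-zero vector by $\lambda$. Define a law $\eta_0$ of element words $Y$ by taking independent bits $h$ with $\mathbb P(h=1)=p$, and multiplying the weight of every nonzero vector by $\lambda$. The normalizing constants are $Z$ and $Z'$. By the definition of $\lambda$, both laws give an edge letter $\sigma$ the distribution
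$$\pi_0(\mathsf A,\mathsf F,\mathsf B,\mathsf V)=(\lambda pw,\ p\bar w,\ q\bar w,\ qw)/Z .$$

The densities of frozen and free sets are $\rho=\pi_0(\mathsf A)$ and $\phi=L\pi_0(\mathsf F)$. Put $\alpha=\rho+\frac LR\eta_0(\text{shared})$. With $H$ denoting entropy, the complexity is
$$\Sigma=H(\mu_0)+\frac LRH(\eta_0)-LH(\pi_0)=\Psi-\alpha\ln\lambda.\tag{6}$$
In the second equality, the terms containing $\ln w,\ln\bar w,\ln p,\ln q$ cancel between the three entropies.

Let $\xi$ be the indicator that a set is frozen, which can be read from any of its letters. Let $\bar\mu$ and $\bar\pi$ be $\mu_0$ and $\pi_0$ conditioned on $\xi=0$. For free or blocked $X$, direct substitution gives
$$\bar\mu(X)=c_0\,(q/p)^{\mathbf 1[X\text{ free}]}\prod_e\bar\pi(\sigma_e),\qquad c_0=\frac{(1-pw)^{L-1}}{q^L}.\tag{7}$$
Therefore
$$T:=LH(\sigma\mid\xi)-H(X\mid\xi)=(1-\rho)\ln c_0+\phi\ln(q/p).$$

Let $P\in\{0,\dots,R\}$ be the position of $\mathsf A$ in $Y$, with $P=0$ if there is none. With $\chi(x)=(1-x)\ln(1-x)$, define
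$$g(x)=\frac LR\chi(Rx)-L\chi(x)=L\sum_{k\ge2}\frac{R^{k-1}-1}{k(k-1)}x^k .$$
Then $g(\rho)=LH(\xi)-\frac LRH(P)$, and the chain rule gives
$$\Sigma=H(\xi)-g(\rho)-T+\frac LRH(Y\mid P).\tag{8}$$

### B. Vanishing complexity

From now until the end of the proof of Theorem 1(b), assume that $L$ is large and $L>\sigma_R$. Write $n=LR$ and $\ell=\ln(1/\rho)$. Estimates not involving $N$ refer to $L\to\infty$, uniformly in $R$.

**Lemma 2.** Some $w$ satisfies $\lambda>1$, $\Sigma=0$, and
$$\frac1n\le\rho\le\frac{5\ln n}n,\qquad L\bar w\asymp n\rho=O(\ell),\qquad p\le\rho^{2-o(1)}.$$
For this $w$, the quantities $\phi$, $T$, $\ln c_0$, and $|g(\rho)-H(\xi)|$ are $O(p\ln^2(1/p))$.

*Proof.* Consider $0<w\le w_1=n^{-1.9/L}$. On this range $p\le n^{-1.8}$, $L\bar w\to\infty$, and $L\bar w\le2\ln(1/p)$. Since $1-\theta=(1+o(1))(R-1)p$,
$$\lambda pw=(1+o(1))\frac{\bar w}{R-1}\gg p .$$
Hence $\lambda>1$, $1\le Z\le3$, and $n\rho\asymp L\bar w$. In particular $\rho\ge1/n$.

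Both $\phi$ and $\ln c_0$ are $O(pL\bar w)$, which gives the bound on $T$. The word $Y$ is determined by $P$ and the positions of $\mathsf F$. The last term of Eq. (8) is therefore at most $\phi\ln(eL/\phi)$, and
$$\Sigma=H(\xi)-g(\rho)+O(p\ln^2(1/p)).\tag{9}$$
The error is $o(\rho)$.

As $w\to0$ with $L,R$ fixed, $\rho\to1/R$ and
$$\Sigma\to\frac1R\Big[\ln R-(L-1)(R-1)\ln\frac R{R-1}\Big]<0 .$$
Next, $1-R\rho\ge\eta_0(\text{vacant})=qw/Z$ and $1-\rho\le1/Z$. The power series of $g$ thus gives
$$g(\rho)\le\frac\rho2g'(\rho)=\frac{\rho L}2\ln\frac{1-\rho}{1-R\rho}\le\frac\rho2\Big(L\ln\frac1w+1\Big).\tag{10}$$
At $w=w_1$ we have $\rho=O(\ln n/n)$. Then $H(\xi)\ge(1-o(1))\rho\ln n$, whereas $g(\rho)\le\rho(0.95\ln n+1)$. So $\Sigma>0$ at $w_1$, and $\Sigma$ has a zero in $(0,w_1)$.

At this zero, Eq. (9) gives $g(\rho)=\rho\ell+O(\rho)$. The bound $g(\rho)\ge n\rho^2/4$ implies $n\rho\le5\ln n$. Equation (10) implies $w^L=O(\rho^2)$, and hence $p\le\rho^{2-o(1)}$. ∎

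We fix this $w$, so that $\alpha=\Psi/\ln\lambda\ge\rho^*$. Write $x\lesssim y$ for $x\le p^{-o(1)}y$. Since $w=p^{1/(L-1)}$, Lemma 2 gives
$$w^{-1},\ n\rho,\ L\bar w\lesssim1,\qquad\sqrt p\lesssim\rho,\qquad n\lesssim p^{-1/2},\qquad\phi,\ T,\ \ln c_0\lesssim p.\tag{11}$$

## V. Analysis of distant pairs

Let $\mu$ be a coupling of $\mu_0$ with itself, and $\eta$ a coupling of $\eta_0$ with itself. Assume that both are invariant under permutations of the edges and have the same edge marginal $\pi$. Primes refer to the second copy. Define
$$\Sigma_2=H(\mu)+\frac LRH(\eta)-LH(\pi),\qquad t=\pi(\mathsf A,\mathsf A)/\rho .$$

**Proposition 3.** If $t\le1-\rho^{0.4}$, then $\Sigma_2\le0$.

Let $D(\cdot\|\cdot)$ denote relative entropy, and let $I$ be the mutual information of $\xi$ and $\xi'$. Since $\Sigma=0$,
$$\Sigma_2=(L-1)I+\mathcal E-\frac LRD(\eta\|\eta_0^{\otimes2}),\tag{12}$$
where
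$$\mathcal E=LD(\pi\|\pi_0^{\otimes2})-D(\mu\|\mu_0^{\otimes2})-(L-1)I .$$
The chain rule and subadditivity of entropy give
$$\mathcal E=2T-\big[LH(\sigma,\sigma'\mid\xi,\xi')-H(X,X'\mid\xi,\xi')\big]\le2T.\tag{13}$$
Let $J$ be the event $P=P'\ne0$. We split the proof at a small absolute constant $t_0$, chosen in Sec. V B.

### A. Intermediate overlaps

Suppose $t_0\le t\le1-\rho^{0.4}$. Put $z=t\rho$ and $v=\rho-z$, so that $\eta(J)=Rz$. Given $J^c$, each of $P,P'$ takes each nonzero value with probability $v/(1-Rz)$. Apply Gibbs' inequality, using as reference the product of these two marginals conditioned on $J^c$. This gives
$$H(P,P'\mid J^c)\le2H(P\mid J^c)-\frac{Rv^2}{(1-Rz)^2},$$
and hence
$$H(P,P')\le-Rz\ln z-2Rv\ln v-2\chi(R\rho)+\chi(Rz)-Rv^2 .$$
Also $H(\xi,\xi')=-z\ln z-2v\ln v-\chi(\rho+v)$. By data processing, $D(\eta\|\eta_0^{\otimes2})\ge2H(P)-H(P,P')$. Therefore
$$LI-\frac LRD(\eta\|\eta_0^{\otimes2})\le g(z)+L\big[\chi(\rho+v)-2\chi(\rho)+\chi(\rho-v)-v^2\big]\le g(z)+3L\rho^3,$$
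where we used $\chi''(x)=1/(1-x)$.

Now $g(z)\le t^2g(\rho)\le t^2H(\xi)+\rho^{2-o(1)}$. Moreover,
$$H(\xi)\ge\rho\ell,\qquad H(\xi'\mid\xi)\le v\Big(\ell+2\ln\frac e{1-t}\Big).$$
Substituting into Eqs. (12) and (13) yields
$$\Sigma_2\le-(1-t^2)H(\xi)+H(\xi'\mid\xi)+\rho^{2-o(1)}\le v\Big(-t\ell+2\ln\frac e{1-t}\Big)+\rho^{2-o(1)} .$$
The bracket is at most $-t_0\ell+O(1)$ for $t\le0.9$, and at most $-0.1\ell+2$ otherwise. Since $v\ge\rho^{1.4}$, we conclude that $\Sigma_2<0$.

### B. Small overlaps

Suppose $t\le t_0$, and put $\Delta=\pi(\mathsf A,\mathsf A)-\rho^2$. The product coupling has $\Sigma_2=0$, so no additive error is allowed here.

*Step 1: extracting a nonnegative cost.* Relative to the product of its marginals, the law of $(\xi,\xi')$ has density
$$\gamma(\xi,\xi')=1+\Delta\frac{(\xi-\rho)(\xi'-\rho)}{\rho^2(1-\rho)^2}.$$
Write $\xi_e=\mathbf 1[\sigma_e=\mathsf A]$, and define the probability law $\tilde\eta=W^{-1}\eta_0^{\otimes2}\prod_e\gamma(\xi_e,\xi'_e)$. An element word has at most one $\mathsf A$, so $\mathbb E_{\eta_0}\prod_{e=1}^k(\xi_e-\rho)=(1-k)(-\rho)^k$. Thus
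$$W=\sum_{k=0}^R\binom Rk(k-1)^2\frac{\Delta^k}{(1-\rho)^{2k}}=1+O(R^2\Delta^2),$$
$$D(\eta\|\eta_0^{\otimes2})=RI-\ln W+D(\eta\|\tilde\eta).$$

Keeping only the cell $\xi=\xi'=1$ in the divergence $I$ gives
$$I\ge(\rho^2+\Delta)\ln\Big(1+\frac\Delta{\rho^2}\Big)-\Delta\ge\frac{\Delta^2}{2(\rho^2+|\Delta|)}.\tag{14}$$
If $|\Delta|\le\rho^{3/2}$, it follows that $n\Delta^2\le4n\rho^{3/2}I=o(I)$. Otherwise $I\ge\Delta\ell/3$, while $n\Delta^2\le t_0n\rho\Delta=O(t_0\ell\Delta)$. A small absolute $t_0$ therefore ensures $\frac LR\ln W\le I/2$. Equation (12) becomes
$$\Sigma_2\le\mathcal E-\mathcal S,\qquad\mathcal S=\frac I2+\frac LRD(\eta\|\tilde\eta).$$
By Eq. (13), we may assume $\mathcal S\le2T\lesssim p$. It remains to prove $\mathcal E\le\mathcal S$.

*Step 2: bounding deviations by the cost.* Equations (11) and (14) give $|\Delta|\lesssim\rho\sqrt{\mathcal S}$. Outside $J$, the ratio $\tilde\eta/\eta_0^{\otimes2}$ is $1+O(|\Delta|/\rho)$ on pairs containing an $\mathsf A$, which have mass at most $2R\rho$. On all other pairs it is $1+O(R|\Delta|)$. Squared Hellinger distance is at most relative entropy, so
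$$\mathcal H^2:=\sum_{J^c}\Big(\sqrt\eta-\sqrt{\eta_0^{\otimes2}}\Big)^2\le2D(\eta\|\tilde\eta)+O(R\Delta^2/\rho)\lesssim\frac RL\mathcal S .$$
For $f\ge0$ vanishing on $J$, the Cauchy–Schwarz inequality gives
$$\sum f\,|\eta-\eta_0^{\otimes2}|\le\mathcal H\Big(\sqrt{\mathbb E_\eta f^2}+\sqrt{\mathbb E_{\eta_0^{\otimes2}}f^2}\Big).\tag{15}$$

Put $d=\pi-\pi_0^{\otimes2}$. Let $\|\cdot\|_{\mathsf F}$ denote absolute mass on entries containing an $\mathsf F$. We use Eq. (15) three times.

1. Take $f=\mathbf 1_{J^c}$. The deviation on $J$ is $R|\Delta|$, so $L\|d\|_1\le2L\mathcal H+n|\Delta|\lesssim\sqrt{n\mathcal S}$.

2. Take $f$ to be the number of letters $\mathsf F$ in one copy. Given one $\mathsf F$, its mean is at most $2+Rp$, so $\mathbb Ef^2\le3R\phi/L$ under both laws. Hence $L\|d\|_{\mathsf F}=O(\mathcal H\sqrt{L\phi/R})\lesssim\sqrt{p\mathcal S}$.

3. Take the indicator that some edge carries $(\mathsf A,\mathsf B)$. Its product probability is $R\rho\,\pi_0(\mathsf B)=O(R^2\rho^2)$. Hence $R|d(\mathsf A,\mathsf B)|=O(R\rho\mathcal H+\mathcal H^2)$, and $L|d(\mathsf A,\mathsf B)|/\rho\lesssim\sqrt{n\mathcal S}$. The same holds for $(\mathsf B,\mathsf A)$.

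Condition on $(\xi,\xi')=c\in\{00,10,01\}$, an event of probability $v_c$. Let $\mu_c,\pi_c$ be the conditional laws in the nonfrozen copies. Let $\bar\mu_c,\bar\pi_c$ be the corresponding products of one or two copies of $\bar\mu,\bar\pi$. The differences $d_c=\pi_c-\bar\pi_c$ have total mass zero and satisfy
$$v_{00}d_{00}=d-\Delta\bar\pi^{\otimes2},\qquad v_{10}d_{10}=d(\mathsf A,\cdot)+\Delta\bar\pi$$
on the letters other than $\mathsf A$. Here $v_{00}\asymp1$ and $v_{10}=v_{01}\asymp\rho$. The three estimates above, with $L\bar\pi(\mathsf B)\lesssim1$ and $L\bar\pi(\mathsf F)\lesssim p$, imply
$$L\|d_c\|_1\lesssim\sqrt{n\mathcal S},\qquad v_cL\|d_c\|_{\mathsf F}\lesssim\sqrt{p\mathcal S}.\tag{16}$$
For $c=10$ or $01$, the $\mathsf V$ entry is minus the sum of the other two.

*Step 3: a quadratic bound on $\mathcal E$.* Define the polynomial
$$\Lambda_c(\zeta)=\mathbb E_{\bar\mu_c}\prod_{e=1}^L\Big(1+\zeta\frac{d_c}{\bar\pi_c}\Big),$$
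where each factor is evaluated at the letters on $e$. It satisfies $\Lambda_c(0)=1$ and $\Lambda_c'(0)=0$. The chain rule and the variational formula for relative entropy give
$$\mathcal E=\sum_cv_c\big[LD(\pi_c\|\bar\pi_c)-D(\mu_c\|\bar\mu_c)\big]\le\sum_cv_c\ln\Lambda_c(1).\tag{17}$$
If $\mathcal S=0$, then every $d_c$ vanishes and we are done.

Otherwise take complex $\zeta$ with $|\zeta|=r:=\sqrt{p^{0.8}/\mathcal S}>1$. Put $\pi_\zeta=\bar\pi_c+\zeta d_c$ and $f=L\|\pi_\zeta\|_{\mathsf F}$. By Eqs. (11) and (16),
$$L\|\zeta d_c\|_1\lesssim p^{0.15},\qquad f=o(w^2),\qquad v_cf\lesssim p^{0.9}.$$
We claim that $|\Lambda_c(\zeta)-1|\lesssim p+f$.

For $c=00$, Eq. (7) gives
$$\Lambda_c(\zeta)=c_0^2\sum_{X,X'}(q/p)^j\prod_e\pi_\zeta(\sigma_e,\sigma'_e),$$
where $j$ counts the free words among $X,X'$. Under $|\pi_\zeta|$, the events $\sigma=\mathsf V$, $\sigma=\mathsf B$, and $\sigma=\sigma'=\mathsf V$ have masses at most $w(1+1/L)$, $2\bar w$, and $w^2(1+1/L)$. The same bounds hold for $\sigma'$. We treat each $j$ separately.

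- For $j=0$, the sum over all pairs of words in $\mathsf B,\mathsf V$ is $(1+O(f/L))^L=1+O(f)$. We must remove the pairs with at most one $\mathsf B$ in some copy. Their absolute weight is $O(w^L+L\bar w\,w^{L-1})\lesssim p$.
- For $j=1$, the absolute weight is $O(p^{-1}fw^{L-1})=O(f)$.
- For $j=2$, the two letters $\mathsf F$ lie on the same edge or on different edges. The absolute weight is $O(p^{-2}[fw^{2L-2}+f^2w^{2L-4}])=O(f)$.

Since $\ln c_0\lesssim p$, the claim follows. For $c=10$ or $01$, the same calculation has one copy and only $j=0,1$.

Because $\Lambda_c-1$ has a double zero at the origin, the Schwarz lemma now gives
$$v_c|\Lambda_c(1)-1|\lesssim p^{0.9}/r^2=p^{0.1}\mathcal S .$$
By Eq. (17), $\mathcal E\le\mathcal S$ for large $L$. This proves Proposition 3. ∎

## VI. Analysis of the planted model

Choose empirical word laws $\mu_N\to\mu_0$ and $\eta_N\to\eta_0$ with equal letter counts on the two sides. To do so, first round the element counts, making the number of owned elements divisible by $L$. This fixes the numbers of frozen and free sets. The number of letters $\mathsf B$ is then matched by altering $o(N)$ blocked words.

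In the *planted model*, we fix an assignment $\omega$ of words with these laws and join equal letters uniformly at random. Let $n_\sigma N$ be the number of edges with letter $\sigma$.

### A. Exclusion of nearby configurations

Given another frozen configuration $\omega'$, call a set *changed* if its bits $h$ differ between $\omega$ and $\omega'$. Let ${\rm dist}(\omega,\omega')$ be the number of changed sets.

**Proposition 4.** For each $\epsilon>0$, with high probability in the planted model, no frozen configuration $\omega'$ satisfies $\epsilon N\le{\rm dist}(\omega,\omega')\le\rho^{1.3}N$.

*Proof.* We choose absolute constants $\kappa$ and then $k_0$, both large, and finally take $L$ large. All letters and word names refer to $\omega$.

*Witnesses.* Given $\omega'$, we mark edges with directions. A mark may point into a changed set if $u_e\ne u'_e$, and into an element if $h_e\ne h'_e$. A mark is an *input* of the vertex it enters and an *output* of the other end. An edge may carry both marks. We require two conditions.

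(i) Every changed set has an input.

(ii) A vertex with an output on an edge has an input on a different edge.

Consider a changed blocked set with $k$ letters $\mathsf B$. In $\omega'$ it is frozen or free, so $j\ge k-1$ of these edges have $u'=0$. Mark $\min\{j,k_0\}$ of them as its inputs. Condition (ii) is automatic if $j\ge2$. If $j=1$, the only possible output is the other $\mathsf B$ edge.

At all other vertices, begin with every permitted input. Conditions (i) and (ii) then follow from the frozen rules. Delete inputs of these other vertices for as long as both conditions remain true.

In the resulting *witness*, each element with an input has an output. Each marked vertex other than a blocked set has either one input, on an edge that is not an output, or two inputs, both on edges that are also outputs. Indeed, an input edge that is not an output suffices by itself, and any two inputs suffice.

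The witness has $mN$ edges, with $\epsilon\le m\le3k_0\rho^{1.3}$. We show that no such witness exists.

*Weights.* Give outputs the following weights.

| Letter | $\mathsf A$ | $\mathsf F$ | $\mathsf B$ | $\mathsf V$ |
|---|---|---|---|---|
| Output of a set | $1/L$ | $\kappa^2$ | $\kappa^2$ | $1/L$ |
| Output of an element | $\kappa$ | $\kappa$ | $1/(\kappa n)$ | $1/(\kappa n)$ |

If the sending end has weight $o_\sigma$, give the receiving end the input weight $e^4m/(n_\sigma o_\sigma)$. On a doubly marked edge, each end gets the geometric mean of its input and output weights. In every case, the two ends have product $e^4m/n_\sigma$.

The weight of a marking at one vertex is the product over its marked half-edges. Let $W_1N$ and $W_2N$ be the sums of the weights of all nonempty admissible markings, over all sets and all elements respectively.

Fix the number $m_\tau N$ of edges of each type $\tau$, where a type specifies the letter and the directions. The number of ways to mark half-edges on both sides is at most
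$$e^{(W_1+W_2)N}\prod_\tau\Big(\frac{n_\sigma}{e^4m}\Big)^{m_\tau N}.$$
There are at most $(mN)^{mN}$ ways to pair them. A given pairing is present with probability at most $\prod_\tau(e/n_\sigma N)^{m_\tau N}$, since $x(x-1)\cdots(x-k+1)\ge(x/e)^k$. The expected number of witnesses is thus at most $e^{(W_1+W_2-3m)N}$. There are polynomially many choices of $(m_\tau)$, so it suffices to prove $W_1,W_2\le m$.

*Vertices other than blocked sets.* By the arithmetic–geometric mean inequality, a two-input marking weighs at most the average of two one-input markings. In these, one of the doubly marked edges is an input and the other is an output. A one-input marking with $i$ outputs is used at most $i$ times. Hence it suffices to count one-input markings with all output weights doubled.

For an input edge $e$, let $\Pi$ be the product of $1+2\times(\text{output weight})$ over the other edges of the vertex. Inputs with letter $\sigma$ contribute at most $(e^4m/o_\sigma)\,\mathbb E[\Pi\mid\sigma]$, where $\Pi$ is taken as zero at blocked sets. At elements, $\Pi$ may be replaced by $\Pi-1$, since an output is required. There are four cases.

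- At a set with input $\mathsf A$ or $\mathsf F$, we have $\Pi\le e^2$ and $o_\sigma=\kappa$.
- A $\mathsf V$ edge belongs to a free set with probability at most $\phi/\pi_0(\mathsf V)\lesssim p$. There $\Pi=O(\kappa^2)$. The contribution is $\lesssim mnp$, which is $o(m)$.
- At an element with input $\mathsf A$ or $\mathsf V$, we have $\Pi-1\le4/(\kappa L)$ and $o_\sigma=1/L$.
- At an element with input $\mathsf B$ or $\mathsf F$, the number of other edges with $h=1$ is ${\rm Bin}(R-1,p)$ conditioned to be positive. As $Rp=o(1)$, we get $\mathbb E[\Pi\mid\sigma]=O(\kappa)$, while $o_\sigma=\kappa^2$.

Together these contribute $O(m/\kappa)+o(m)$.

*Blocked sets.* Since $n_{\mathsf B}\asymp n\rho$, an input has weight $x=O(\kappa m/\rho)=O(\kappa k_0\rho^{0.3})$. A doubly marked edge has weight $\kappa\sqrt x$. At a set with $k$ letters $\mathsf B$, the outputs contribute a factor of at most $e(1+\kappa^2)^k$.

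If there are fewer than $k_0$ inputs, then $k\le k_0$. The total weight at the set is then $O_{\kappa,k_0}(x)$, because a lone input is not doubly marked. Such sets have density at most $\sum_{k\le k_0}(L\bar w)^kw^{L-k}\lesssim p$. Their contribution is $\lesssim mp/\rho$, which is $o(m)$.

Markings with $k_0$ inputs contribute at most
$$e\,(2\kappa\sqrt x)^{k_0}\,\mathbb E_{\mu_0}\big[k^{k_0}(1+\kappa^2)^k\big]\le O_{\kappa,k_0}\big(x^{k_0/2}\rho^{-C_\kappa}\big).$$
Here $C_\kappa$ depends only on $\kappa$. We used $k^{k_0}\le k_0!\,e^k$, the binomial generating function, and $L\bar w=O(\ell)$. Taking $0.3(k_0/2-1)>C_\kappa+1$ makes this contribution $o(m)$.

Thus $W_1,W_2\le m$ for large $\kappa$, $k_0$, $L$, and then $N$. ∎

### B. Construction of a packing

**Proposition 5.** For some $\delta>0$, with high probability in the planted model, $\nu\ge\alpha N-o(N)$ and
$$C(K)\ge(L-1)K+\alpha N-o(N)\qquad\text{for }\alpha N\le K\le(\alpha+\delta)N .$$

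*Proof.* Consider the subgraph formed by the free sets and their edges. The planted model converges locally in probability to the branching tree with word laws $\mu_0,\eta_0$.

In this tree, a free set reaches on average at most $n\phi/\pi_0(\mathsf V)=o(1)$ other free sets through vacant elements. Each of those reaches on average at most two more through its shared element. The exploration is therefore subcritical, and all but $o(N)$ shared elements lie in tree components. A positive fraction lie in tree components with no other shared element.

Root each tree component at a shared element. Choose one child set of every shared element, which is possible because it has at least two neighbors. Two chosen sets cannot meet at a vacant element: one of them would be a child of that element, whereas its parent is a shared element. The chosen sets and the frozen sets thus form a packing of size $\alpha N-o(N)$.

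In a tree component with only one shared element, a second free set covers $L-1$ new elements. This gives the second assertion. ∎

## VII. Exact threshold and comparison

### A. Completion of the proof

*Proof of Theorem 1(b).* The expected number of frozen configurations with laws $\mu_N,\eta_N$ and letter law $\pi_N$ is
$$\binom N{N\mu_N}\binom M{M\eta_N}\Big/\binom{LN}{LN\pi_N}=e^{N\Sigma+o(N)}=e^{o(N)} .$$
Let $\mathcal N$ count those for which the conclusions of Propositions 4 and 5 hold. Conditioning on a given configuration yields the planted model, so $\mathbb E\mathcal N=e^{o(N)}$.

Consider pairs counted by $\mathcal N^2$. None has distance between $\epsilon N$ and $\rho^{1.3}N$. A configuration is determined by its bits $h$. Hence each has at most $e^{\epsilon'N}$ partners within distance $\epsilon N$, where $\epsilon'\to0$ as $\epsilon\to0$.

For the remaining pairs, ${\rm dist}/N\le2(1-t)\rho+2\phi+o(1)$, so their limiting overlaps satisfy $t\le1-\rho^{0.4}$. The same multinomial formula gives the exponent $\Sigma_2$ for each pair of empirical laws. Symmetrizing the word laws can only increase this exponent. Proposition 3, continuity of entropy, and the polynomial number of empirical laws bound the total contribution by $e^{o(N)}$.

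Consequently,
$$\mathbb P(\mathcal N>0)\ge\frac{(\mathbb E\mathcal N)^2}{\mathbb E\mathcal N^2}\ge e^{-\epsilon'N-o(N)} .$$
As $\epsilon'$ is arbitrary, Eq. (3) implies that the bounds of Proposition 5 hold with high probability in the original model, up to $o(N)$. Since $\alpha\ge\rho^*$, part (a) gives $\alpha=\rho^*$ and $\nu/N\to\rho^*$. Equation (2) and Proposition 5 then give equality in Eq. (5) up to $\rho^*+\delta$.

Finally, $\alpha\le\rho+\phi\le6\ln n/n$, and
$$1-R\alpha\ge\pi_0(\mathsf V)-n\pi_0(\mathsf F)\ge(qw-np)/Z>0 .\qquad∎$$

*Proof of Theorem 1(c).* As $w\to0$, we have $\Psi=\frac LR\ln\frac1w+O(1)$ and $\ln\lambda=L\ln\frac1w+O(1)$. Hence $\rho^*\le1/R$.

The theorem of [2] states that, for $L<\sigma_R$ and $L\mid M$, a uniformly random simple $R$-regular $L$-uniform hypergraph on $M$ vertices has a perfect matching with high probability. Our model produces such a hypergraph with probability bounded away from zero. Equation (3) therefore gives $\nu/N\to1/R$, and part (a) forces $\rho^*=1/R$. ∎

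### B. Comparison with earlier thresholds

The predicted threshold satisfies $\rho_x^{\rm RS}\ge(LR)^{-1/2}$. Under the hypotheses of Theorem 1(b), the ratio $\rho^*/\rho_x^{\rm RS}$ is therefore $O(\ln(LR)/\sqrt{LR})$. The RS and LP values are strictly too large on the whole interval $\rho^*<\rho_x<\min\{\rho_x^{\rm RS},1/R\}$, although the RS solution is locally stable there.

Part (a) applies to the example $(L,R)=(9,3)$ of [1], where $\rho_x^{\rm RS}=0.2$. Taking $w=1/2$ gives $\lambda=65025/511$, $\Psi=0.9539\ldots$, and $\ln\lambda=4.8461\ldots$. Hence $\rho^*<0.197$. This also improves the first-moment bound of [3], whose exponent is still positive at $0.197$.

When $L/\ln R\to\infty$, Lemma 2 and the series for $g$ give
$$\rho^*\sim\frac{2\ln(LR)}{L(R-1)} .$$
The greedy threshold computed in [1] is asymptotically half of this value.

## VIII. Summary and Discussion

We determined the low-density threshold at which the LP and RS values of max-COV stop being optimal, for all but finitely many $(L,R)$. It is the 1RSB density of Eq. (4). For large $L>\sigma_R$, the slope of the optimal cover ratio drops there from $R$ to $R(L-1)/L$. For $R=2$, the formula agrees with the independence ratio in [4,5]. For $R\ge3$ it gives the matching ratio of random regular hypergraphs beyond the perfect-matching boundary.

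The constant $L_0$ has not been made explicit, so for a particular small pair such as $(9,3)$ only the upper bound is established. Some exceptions are necessary, since the formula is not exact for $R=2$ and $3\le L\le19$ (see [5]). The theorem concerns optimal values and does not provide an efficient algorithm reaching $\rho^*$. Identifying the exceptional pairs for $R\ge3$ and treating the high-density threshold are natural next steps.
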